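\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{prop}{Proposition}
\newtheorem{assumption}{Assumption}
\newtheorem{remark}{Remark}
\newcommand{\bA}{\bm{A}}\newcommand{\bB}{\bm{B}}\newcommand{\bD}{\bm{D}}
\newcommand{\bG}{\bm{G}}\newcommand{\bI}{\bm{I}}\newcommand{\bJ}{\bm{J}}
\newcommand{\bK}{\bm{K}}\newcommand{\bM}{\bm{M}}\newcommand{\bQ}{\bm{Q}}
\newcommand{\bS}{\bm{S}}\newcommand{\bW}{\bm{W}}\newcommand{\bX}{\bm{X}}
\newcommand{\bY}{\bm{Y}}\newcommand{\bZ}{\bm{Z}}\newcommand{\bPi}{\bm{\Pi}}
\newcommand{\bu}{\bm{u}}\newcommand{\bv}{\bm{v}}\newcommand{\bw}{\bm{w}}
\newcommand{\bx}{\bm{x}}\newcommand{\by}{\bm{y}}
\newcommand{\E}{\mathbb{E}}\newcommand{\R}{\mathbb{R}}\newcommand{\Sph}{\mathbb{S}}
\newcommand{\cC}{\mathcal{C}}\newcommand{\cD}{\mathcal{D}}\newcommand{\cG}{\mathcal{G}}
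\newcommand{\sfc}{\mathsf{c}}\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Lip}{\mathsf{Lip}}\newcommand{\Var}{\mathsf{Var}}
\newcommand{\tmix}{t_{\mathsf{mix}}}\newcommand{\free}{\mathsf{free}}

\title{Melting a spin glass with weak asymmetry: Cutoff for spherical Sherrington--Kirkpatrick dynamics at every temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper studies the Langevin dynamics of the spherical Sherrington--Kirkpatrick model when the couplings $J_{ij}$ and $J_{ji}$ have correlation $\tau<1$. In 1987, Crisanti and Sompolinsky predicted from a mean-field calculation that any amount of asymmetry destroys the spin glass phase. Their calculation leaves two questions open: (1) whether the finite system reaches its steady state quickly from every initial state; (2) how long this takes.

We answer both. At every positive temperature and for every $\tau\in(-1,1)$, the dynamics in dimension $n$ has total-variation cutoff at time $(\log n)/(2\gamma)$, with an explicit rate $\gamma>0$ and a window $O(\log\log n)$. The theory (1) is non-asymptotic, and gives the order of the mixing time even when $1-\tau$ is a small negative power of $n$; (2) yields the same cutoff time for couplings with a finite fourth moment; (3) locates the ferromagnetic bias at which mixing becomes exponentially slow. At low temperature and weak asymmetry, the steady-state correlation time has the predicted order $(1-\tau)^{-3}$, whereas the relaxation time $1/\gamma$ has the larger order $(1-\tau)^{-4}$.
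\end{abstract}

\tableofcontents

\section{Introduction}

Many large systems, including neural networks and ecological communities, have interactions that are random and not reciprocal. A basic model consists of $n$ real spins that move on the sphere $\Sph:=\{\bx\in\R^n:|\bx|^2=n\}$ according to the generator
\begin{equation}\label{eq:gen}
\mathcal{L}f(\bx)=\Delta_{\Sph}f(\bx)+\langle\bA\bx,\nabla_{\Sph}f(\bx)\rangle .
\end{equation}
Here $\bA=\beta\bJ$, where $\beta$ is the inverse temperature and $\bJ$ is a random matrix whose entries $J_{ij},J_{ji}$ have correlation $\tau$. For $\tau=1$ this is the Langevin dynamics of the spherical Sherrington--Kirkpatrick (SK) model. When $\beta>1$, that model is a spin glass \cite{KTJ76} and its dynamics ages \cite{CD95,BDG01}. Crisanti and Sompolinsky \cite{CS87} predicted that for any $\tau<1$ the glass phase disappears at all positive temperatures; see also \cite{HGS86}. They further predicted that a ferromagnetic phase survives, and that the correlation time diverges like $(1-\tau)^{-3}$ as $\tau\uparrow1$.

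\subsection{Motivation and challenges}

The absence of a glass phase should mean that the system forgets any initial state quickly. To our knowledge, this has not been proved at low temperature, even for independent couplings ($\tau=0$). There are two obstacles.

\paragraph{The order of limits.}
Mean-field theory sends $n\to\infty$ on a bounded time interval, usually from an initial state independent of $\bJ$. It does not exclude traps that depend on $\bJ$, and it does not identify the stationary law of the finite system. Moreover, it follows a few averaged observables. As we shall see, the autocorrelation decays much faster than the memory of the initial state.

\paragraph{No reversibility and no convexity.}
For $\tau<1$ no formula for the stationary law is available, so methods built on a Gibbs measure do not apply. The Bakry--\'Emery criterion does not need reversibility, but it sees only the symmetric part of $\bJ$. The curvature is positive only if, asymptotically,
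\begin{equation}\label{eq:classical}
(\text{curvature criterion})\qquad \beta<1/\sqrt{8(1+\tau)} .
\end{equation}
A proof for all $\beta$ has to use the antisymmetric part.

\subsection{Our approach and contributions at a glance}

\paragraph{Asymmetry and renewal.}
We write the process as the direction of a homogeneous diffusion in $\R^n$. The squared length of this diffusion nearly solves a scalar renewal equation, whose kernel is built from $\frac1n\|e^{t\bA}\|_{\mathrm F}^2$. Asymmetry enters through this kernel. When $\tau=0$, the terms $\bv,\bJ\bv,\bJ^2\bv,\ldots$ of a Neumann series are nearly orthonormal for any fixed unit vector $\bv$, and a version of this fact holds for each $\tau$. It implies that, for $\tau<1$, the accumulated thermal noise grows at a strictly larger exponential rate than any eigenmode of $\bA$. We turn this gap into a contraction by coupling two copies of the diffusion with suitably matched initial lengths.

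\paragraph{Our contributions.}
\begin{itemize}
\item We prove cutoff for all $\beta>0$ and $\tau\in(-1,1)$, at the time
\[
(\text{our theory})\qquad \tmix=\frac{\log n}{2\gamma}+O(\log\log n),
\]
where $\gamma$ is explicit. For example, $\gamma=\sqrt{1+\beta^2}-\beta$ when $\tau=0$.
\item We show that the stationary law of the finite system has no spin glass order, and we compute its autocorrelation. This confirms the $(1-\tau)^{-3}$ law. Mixing is governed by a second and longer scale, $(1-\tau)^{-4}$.
\item With a rank-one (for instance, ferromagnetic) term added to $\bJ$, we find the exact threshold between logarithmic and exponential mixing, and the cutoff time everywhere below it.
\end{itemize}

\subsection{Notation}

We write $|\bx|$ for the Euclidean norm, and $\|\bM\|$ and $\|\bM\|_{\mathrm F}$ for the spectral and Frobenius norms. For a random vector, $\|\bZ\|_{L^p}:=(\E|\bZ|^p)^{1/p}$. The Lipschitz constant $\Lip(f)$ of $f:\Sph\to\R$ refers to the Euclidean distance. Convolution means $(f*g)(t):=\int_0^tf(t-s)g(s)\,ds$. The letters $c,C$ denote positive universal constants that may change from line to line, and $a\lesssim b$ means $a\le Cb$. We always take $n$ sufficiently large.

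\section{Problem formulation}

\paragraph{Model.}
Fix $\beta>0$, $\tau\in(-1,1)$, $\theta\ge0$ and a deterministic unit vector $\bu\in\R^n$, and let
\begin{equation}\label{eq:model}
\bA=\beta\big(\bJ+\theta\bu\bu^\top\big),\qquad
\bJ=\sqrt{\tfrac{1+\tau}{2}}\,\bS+\sqrt{\tfrac{1-\tau}{2}}\,\bK .
\end{equation}
The pure spin glass has $\theta=0$. A ferromagnetic bias corresponds to $\bu=n^{-1/2}(1,\ldots,1)^\top$.

\begin{assumption}\label{as:J}
The matrix $\bS$ is symmetric, $\bK$ is antisymmetric, and both have zero diagonal. The variables $\sqrt{n-1}\,S_{ij}$ and $\sqrt{n-1}\,K_{ij}$ $(i<j)$ are independent standard Gaussians.
\end{assumption}

\begin{remark}
Using $n-1$ in place of $n$ gives $\E[\bS^2]=-\E[\bK^2]=\bI$ exactly. It amounts to changing $\beta$ by a factor $1+O(1/n)$.
\end{remark}

Given any real matrix $\bA$, let $(\bX_t)$ be the diffusion with generator \eqref{eq:gen} and let $P_t$ be its semigroup. The symbol $\E_{\bx}$ denotes expectation over this diffusion started at $\bx$, with $\bA$ held fixed. Since $\mathcal L$ is elliptic and $\Sph$ is compact, there is a unique stationary law $\pi$. By uniqueness, $\pi$ is invariant under $\bx\mapsto-\bx$.

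\paragraph{Goal.}
We wish to determine the distance to stationarity and the mixing time,
\[
d_{\bx}(t):=\|P_t(\bx,\cdot)-\pi\|_{\mathsf{TV}},\qquad
\tmix(\delta):=\inf\Big\{t:\sup_{\bx\in\Sph}d_{\bx}(t)\le\delta\Big\}.
\]
There is \emph{cutoff} if the leading order of $\tmix(\delta)$ is the same for all $\delta\in(0,1)$.

\section{Mixing and the steady state}

\subsection{The relaxation rate}

The map $\zeta\mapsto\zeta+\tau/\zeta$ takes $\{|\zeta|>1\}$ conformally onto the exterior of the ellipse with semi-axes $1+\tau$ and $1-\tau$. This ellipse is the limiting spectrum of $\bJ$. Let $\zeta(z)$ be the inverse map, and set
\begin{equation}\label{eq:chi}
\chi(x):=\frac1\pi\int_{\R}\frac{d\omega}{|\zeta(x+i\omega)|^2-1},\qquad x>1+\tau .
\end{equation}
Define $\nu$, the rate $\gamma$ and the correlation function $\cC$ by
\begin{equation}\label{eq:rate}
\chi(\nu)=\beta,\qquad \gamma:=\beta(\nu-1-\tau),\qquad
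\cC(t):=\frac1{\pi\beta}\int_{\R}\frac{\cos(\beta\omega t)\,d\omega}{|\zeta(\nu+i\omega)|^2-1}.
\end{equation}
In words, $\beta\nu$ is the Lagrange multiplier that enforces the spherical constraint $\cC(0)=1$, and $\gamma$ is its distance from the spectrum of $\beta\bJ$. The pair $(\nu,\cC)$ describes the stationary mean-field solution, which goes back to \cite{CS87}. The next proposition is proved in Appendix~\ref{app:rate}.

\begin{prop}\label{prop:rate}
The equation $\chi(\nu)=\beta$ has a unique solution, and $c(1-\tau)^4/(1+\beta)\le\gamma\le1$. For fixed $\beta>1$, as $\tau\uparrow1$,
\begin{equation}\label{eq:scales}
\frac1\gamma\sim\frac{4(\beta-1)^2}{\beta\,(1-\tau)^4},\qquad
\int_0^\infty\cC(t)\,dt\sim\frac{2(\beta-1)^2}{\beta^2(1-\tau)^3}.
\end{equation}
\end{prop}

\subsection{Theoretical guarantees}

We begin with the pure spin glass. Theorems~\ref{thm:cutoff}--\ref{thm:univ} are proved in Appendix~\ref{app:main}. Put
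\[
t_\star:=\frac{\log n}{2\gamma},\qquad L:=\frac{(2+\beta)\log n}{1-\tau}.
\]

\begin{theorem}[cutoff]\label{thm:cutoff}
Suppose that Assumption~\ref{as:J} holds, that $\theta=0$, and that $L\le n^{c_0}$ for a sufficiently small universal constant $c_0>0$. Fix any $\bx_0\in\Sph$. With probability $1-O(n^{-1/25})$, for all $0\le t\le2t_\star$,
\begin{equation}\label{eq:cutoff}
\sup_{\bx\in\Sph}d_{\bx}(t)\le L^Ce^{-\gamma(t-t_\star)}
\qquad\text{and}\qquad
d_{\bx_0}(t)\ge1-L^Ce^{-\gamma(t_\star-t)} .
\end{equation}
In particular, $2\gamma\,\tmix(\delta)=\log n+O(\log L)$ for each fixed $\delta\in(0,1)$.
\end{theorem}

\begin{theorem}[steady state]\label{thm:steady}
Under the assumptions of Theorem~\ref{thm:cutoff}, the following hold with probability $1-O(n^{-1/25})$:
\begin{enumerate}
\item (concentration) $\Var_\pi(f)\le L^C\,\Lip(f)^2$ for every Lipschitz function $f$;
\item (autocorrelation) for all $\bx\in\Sph$ and $s,t\ge0$,
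\[
\E_{\bx}\Big|\tfrac1n\langle\bX_s,\bX_{s+t}\rangle-\cC(t)\Big|\le L^Ce^{-\gamma s/2}+n^{-c_0}.
\]
\end{enumerate}
\end{theorem}

Several consequences are worth noting.
\begin{itemize}
\item \emph{No critical temperature.} In contrast to \eqref{eq:classical}, every fixed $\beta$ is allowed, and the window is $O(\log\log n)$. The upper bound covers initial states that depend on $\bJ$.
\item \emph{Vanishing asymmetry.} Fix $\beta>1$ and let $\tau\to1$ with $1-\tau=n^{-o(1)}$. Then there is still cutoff, at
\[
\tmix(\delta)\sim\frac{2(\beta-1)^2}{\beta}\cdot\frac{\log n}{(1-\tau)^4}.
\]
This remains the correct order of magnitude down to $1-\tau=n^{-c_0/2}$.
\item \emph{No spin glass order.} Apply part 1 of Theorem~\ref{thm:steady} to linear functions. Two independent samples from $\pi$ then have overlap $\frac1n\langle\bx,\bx'\rangle$ with second moment at most $L^C/n$. For $\tau=1$ and $\beta>1$, the overlap has size $1-1/\beta$ instead \cite{KTJ76}.
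\item \emph{Memory outlasts correlation.} When $\tau=0$ we have $\chi(x)=(x^2-1)^{-1/2}$, so that
\[
\cC(t)=e^{-t}\quad\text{for every }\beta,\qquad\text{while}\qquad\gamma=\sqrt{1+\beta^2}-\beta .
\]
For weak asymmetry, the two time scales in \eqref{eq:scales} even have different exponents. The slow scale is seen from every fixed start $\bx_0$. The proof shows that the memory is stored in the direction $e^{t\bA}\bx_0$, whereas the autocorrelation tests the direction $\bx_0$.
\end{itemize}

\subsection{Ferromagnetic bias and non-Gaussian couplings}

We now keep the parameters fixed as $n\to\infty$. Let $\theta_{\mathrm c}:=\zeta(\nu)>1$. Let $\lambda:=\theta+\tau/\theta$ if $\theta>1$, and $\lambda:=1+\tau$ otherwise. Then $\theta<\theta_{\mathrm c}$ if and only if $\lambda<\nu$.

\begin{theorem}[phase transition]\label{thm:spike}
Suppose that Assumption~\ref{as:J} holds, and fix $\beta,\tau,\theta$.
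\begin{enumerate}
\item If $\theta<\theta_{\mathrm c}$, then $\tmix(\delta)/\log n\to1/(2\beta(\nu-\lambda))$ in probability for each $\delta\in(0,1)$.
\item If $\theta>\theta_{\mathrm c}$, there is $b=b(\beta,\tau,\theta)>0$ such that $\tmix(1/4)\ge e^{bn}$ with probability tending to one.
\end{enumerate}
\end{theorem}

For instance, $\theta_{\mathrm c}=\sqrt{1+\beta^{-2}}$ when $\tau=0$. A bias $\theta\le1$ leaves the cutoff time unchanged.

\begin{theorem}[universality]\label{thm:univ}
Fix $\beta,\tau$ and let $\theta=0$. Replace the standard Gaussian in Assumption~\ref{as:J} by any fixed law with mean zero, variance one and a finite fourth moment. Then $\tmix(\delta)/t_\star\to1$ in probability for each $\delta\in(0,1)$.
\end{theorem}

\section{The key ingredient behind Theorems~\ref{thm:cutoff}--\ref{thm:univ}}

All four results follow from a theorem about a deterministic matrix. Replacing $\bA$ by $\bB=\bA-\mu\bI$, with $\mu\in\R$, does not change \eqref{eq:gen}. Define
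\[
k_{\bB}(t):=\frac2n\|e^{t\bB}\|_{\mathrm F}^2,\qquad
\cC_{\bB}(t):=\frac2n\int_0^\infty\tr\big(e^{r\bB^\top}e^{(r+t)\bB}\big)\,dr .
\]

\begin{assumption}\label{as:B}
Let $\Lambda\ge2$, $\alpha\in[1/\Lambda,1]$ and $\eta\in[n^{-1/2},\Lambda^{-C_0}]$, where $C_0$ is a sufficiently large universal constant. Let $k$ be a continuous probability density on $[0,\infty)$ with tail $\bar k(t):=\int_t^\infty k$. Assume the following.
\begin{enumerate}
\item \textbf{Stability.} $\|\bB\|\le\Lambda$, and $\|e^{t\bB}\|\le\Lambda e^{-\alpha t}$ for all $t\ge0$.
\item \textbf{Hazard rate.} $2\alpha\bar k(t)\le k(t)\le\Lambda\bar k(t)$ for all $t\ge0$.
\item \textbf{Approximation.} $\int_0^\infty|k_{\bB}-k|\le\eta$.
\end{enumerate}
\end{assumption}

Whenever this assumption is in force, we write $a\preceq b$ for $a\le\Lambda^Cb$.

\begin{theorem}[deterministic couplings]\label{thm:det}
There is a universal constant $C_1\ge2$ with the following property. Suppose that Assumption~\ref{as:B} holds, and put $\kappa:=C_1\log\Lambda/\log(1/\eta)$. Then $\kappa\le1/2$, and for all $\bx\in\Sph$, $s,t\ge0$ and Lipschitz $f$:
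\begin{enumerate}
\item (contraction) $\Lip(P_tf)\preceq e^{-(1-\kappa)\alpha t}\Lip(f)$ and $\Var_\pi(f)\preceq\Lip(f)^2$;
\item (total variation) $d_{\bx}(t)\preceq\sqrt n\,e^{-(1-\kappa)\alpha t}$ and $1-d_{\bx}(t)\preceq e^{\kappa\alpha t}/|e^{t\bB}\bx|$;
\item (correlation) $\E_{\bx}\big|\frac1n\langle\bX_s,\bX_{s+t}\rangle-\cC_{\bB}(t)\big|\preceq e^{-\alpha s}+\eta^{1/4}$.
\end{enumerate}
\end{theorem}

The proof is in Appendix~\ref{app:det}. The essential requirement is a single shift $\mu$ that makes $\bB$ strictly stable and gives $k_{\bB}$ mass close to one. For $\bA=\beta\bJ$, the limiting mass is $\chi(\mu/\beta)/\beta$. When $\tau=1$, the function $\chi$ is bounded by $1$, and no such shift exists for $\beta>1$. When $\tau<1$, it diverges at the edge of the spectrum, and the shift always exists.

\section{Prior art}

The model and its mean-field solution are due to \cite{CS87}; see \cite{GL26} for a recent physics treatment. Rigorous mean-field limits for asymmetric couplings begin with \cite{BG95}, and their universality was proved in \cite{DLZ21}. The recent paper \cite{MV26} derives the limit of the fully asymmetric spherical model with a signal. The paper \cite{AB26} treats a different non-reciprocal model, made of two coupled spherical glasses, and proves stationarity of its limit at high temperature. These works take $n\to\infty$ first, and they do not bound the mixing time of the finite system.

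More is known for reversible dynamics. The work \cite{GJ19} bounds the spectral gap of spherical $p$-spin glasses at high and at low temperature, \cite{GGY26} studies mixing for the symmetric spiked model, and \cite{OAI26} proves cutoff for the symmetric Ising SK model when $\beta<1$. General cutoff criteria are available for non-negatively curved diffusions \cite{CF24,Sal25} and for certain perturbations of them \cite{Ped26}. At low temperature our process is non-reversible and has curvature of order $-\beta$.

Several of our tools come from earlier work. A Volterra equation for the spherical constraint underlies \cite{CD95,BDG01}, and passing to the direction of a homogeneous diffusion is classical \cite{Kha67}. Our addition is to apply the renewal equation, at finite $n$, to the difference of two coupled trajectories. The growth of $\frac1n\|e^{t\bJ}\|_{\mathrm F}^2$ was studied in \cite{CM98,EKR23}, and the autocorrelation of the unconstrained linear system in \cite{MBO18}. For the rank-one term we use the determinant criterion of \cite{Tao13}, together with the zero-counting and conjugation argument by which \cite{CWC21} isolates a real outlier. The location of the outlier for elliptic matrices is known from \cite{OR14}.

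\section{Discussion}

We have shown that the spherical SK dynamics mixes in logarithmic time at every positive temperature once the couplings are not symmetric, and we have identified the cutoff time.

Some questions remain. Our exponent $c_0$ is far from optimal. Near the right edge of the spectrum, the eigenvalue spacing should be of order $\sqrt{(1-\tau)/n}$. Comparing this with $\gamma\asymp(1-\tau)^4$ suggests a crossover at $1-\tau\asymp n^{-1/7}$, but this is only a heuristic. We also do not determine the exact window or the cutoff profile, and Theorem~\ref{thm:spike} leaves out the point $\theta=\theta_{\mathrm c}$. Finally, the proof relies on the linearity of the force, so it does not cover Ising spins or $p$-spin interactions with $p\ge3$.

\appendix

\section{Preliminaries}

This section collects three lemmas, whose proofs are in Appendix~\ref{app:aux}.

The large-$n$ model of $\bJ$ is an operator on the full Fock space over $\mathbb C^2$, with vacuum vector $\Omega$ \cite{VDN92}. Let $V_\pm$ be the creation operators of the unit vectors $\big(\sqrt{(1+\tau)/2},\pm i\sqrt{(1-\tau)/2}\big)$. They are isometries with $V_-^*V_+=\tau$ and $V_-^*\Omega=0$. Set
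\[
\sfc:=V_++V_-^*=\sqrt{\tfrac{1+\tau}2}\,s_1+i\sqrt{\tfrac{1-\tau}2}\,s_2,\qquad g(t):=\|e^{t\sfc}\Omega\|^2,
\]
where $s_1,s_2$ are the standard free semicircular operators.

\begin{lemma}[Neumann expansion]\label{lem:free}
Let $z$ lie outside the ellipse and write $\zeta=\zeta(z)$. The vectors $e_m:=V_+^m\Omega$ are orthonormal, and
\begin{equation}\label{eq:neumann}
\|(z-\sfc)^{-1}\|\le\frac{|\zeta|}{(|\zeta|-1)^2},\qquad (z-\sfc)^{-1}\Omega=\sum_{m\ge0}\zeta^{-m-1}e_m .
\end{equation}
Moreover, for $t\ge0$ and $x>1+\tau$,
\begin{gather}
|g'(t)|\le2(1+\tau)g(t),\qquad g(t)\ge c(1+t)^{-3}e^{2(1+\tau)t},\label{eq:g}\\
\chi(x)=2\int_0^\infty e^{-2xr}g(r)\,dr,\qquad
\cC(t)=2\int_0^\infty e^{-\beta\nu(2r+t)}\big\langle e^{\beta r\sfc}\Omega,e^{\beta(r+t)\sfc}\Omega\big\rangle\,dr.\label{eq:planch}
\end{gather}
\end{lemma}

For $0<\rho\le1$, let $\cD_\rho:=\{z:|\zeta(z)|\ge1+\rho\}$, and let $\Gamma_\rho$ be its boundary. This ellipse has length at most $8\pi$ and lies in $\{\operatorname{Re}z\le1+\tau+2\rho\}$.

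\begin{lemma}[finite-$n$ comparison]\label{lem:rmt}
Suppose that Assumption~\ref{as:J} holds. Fix $n^{-1/100}\le\rho\le1$ and a unit vector $\bv\in\R^n$. With probability $1-O(n^{-1/25})$:
\begin{enumerate}
\item $\|\bJ\|\le3$, and $\|(z-\bJ)^{-1}\|\le4\rho^{-2}$ for all $z\in\cD_\rho$;
\item for all $f_1,f_2$ holomorphic on and inside $\Gamma_\rho$, both $\bv^\top f_1(\bJ^\top)f_2(\bJ)\bv$ and $\frac1n\tr f_1(\bJ^\top)f_2(\bJ)$ lie within $n^{-1/25}\max_{\Gamma_\rho}|f_1|\max_{\Gamma_\rho}|f_2|$ of $\langle\Omega,f_1(\sfc^*)f_2(\sfc)\Omega\rangle$.
\end{enumerate}
\end{lemma}

By Cauchy's formula on $\Gamma_\rho$, part 1 implies
\begin{equation}\label{eq:expJ}
\|e^{t\bJ}\|\le16\rho^{-2}e^{(1+\tau+2\rho)t}\qquad\text{for all }t\ge0 .
\end{equation}

The last lemma is a quantitative form of the classical renewal theorem for hazard rates that are bounded below. Let $U:=\sum_{m\ge1}k^{*m}$. Recall that for continuous $\psi$, the unique continuous solution of $\varphi=\psi+k*\varphi$ is $\varphi=\psi+U*\psi$.

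\begin{lemma}[renewal]\label{lem:renewal}
Let $k$ be as in Assumption~\ref{as:B}, and put $U_\infty:=1/\int_0^\infty\bar k$. Then $0\le U\le\Lambda$, $2\alpha\le U_\infty\le\Lambda$, and $|U(t)-U_\infty|\le\Lambda e^{-2\alpha t}$.
\end{lemma}

\section{Proof for deterministic couplings (Theorem~\ref{thm:det})}\label{app:det}

\subsection{Proof outline and the homogeneous lift}

Let $\bW$ be a standard Brownian motion in $\R^n$, and consider
\begin{equation}\label{eq:lift}
d\bY_t=\bB\bY_t\,dt+\sqrt{2/n}\,|\bY_t|\,d\bW_t,\qquad\bY_0\ne\bm0 .
\end{equation}
The coefficients are globally Lipschitz. The solution never vanishes, because $\log|\bY_t|$ has bounded drift and bounded diffusion coefficient. Its generator is
\[
\cG=\langle\bB\by,\nabla\rangle+\tfrac1n|\by|^2\Delta .
\]
This operator preserves functions that are homogeneous of degree zero, and on such functions its restriction to $\Sph$ is \eqref{eq:gen}. Hence we may take $\bX_t=\sqrt n\,\bY_t/|\bY_t|$, and we are free to choose the length $|\bY_0|$.

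We use this freedom to remove the one non-decaying mode from the difference of two solutions. This gives a contraction up to the time
\[
T:=\frac1{2\alpha}\log\frac1\eta ,
\]
which we then iterate. The appropriate notion of length is
\[
q(\by):=\int_0^\infty|e^{t\bB}\by|^2dt=\langle\by,\bQ\by\rangle .
\]
By Assumption~\ref{as:B}, the symmetric matrix $\bQ$ satisfies
\begin{equation}\label{eq:Q}
\bB^\top\bQ+\bQ\bB=-\bI,\qquad\frac{|\by|^2}{2\Lambda}\le q(\by)\le\Lambda^3|\by|^2,\qquad\Big|\frac2n\tr\bQ-1\Big|\le\eta .
\end{equation}

\paragraph{Moment bounds.}
Let $\bY,\bY'$ solve \eqref{eq:lift} with the same $\bW$, and put $\bD:=\bY-\bY'$. Both $\bZ=\bY$ and $\bZ=\bD$ obey $d\bZ=\bB\bZ\,dt+\sqrt{2/n}\,r_t\,d\bW$ with $|r_t|\le|\bZ_t|$. Here $r_t=|\bY_t|$ in the first case and $r_t=|\bY_t|-|\bY'_t|$ in the second. It\^o's formula gives
\[
dq(\bZ)=\Big(-|\bZ|^2+r_t^2\,\tfrac2n\tr\bQ\Big)dt+2\sqrt{2/n}\,r_t\langle\bQ\bZ,d\bW\rangle .
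\]
The drift is at most $\eta|\bZ|^2$, and for $\bZ=\bY$ so is its absolute value. The quadratic variation grows at rate $\preceq q(\bZ)^2/n\le\eta\,q(\bZ)^2$. Therefore $q(\bZ)^p$ has drift at most $\Lambda^C\eta\,q(\bZ)^p$ for $p\in\{1,4\}$, and also for $p=-4$ when $\bZ=\bY$. Since $C_0$ is large, $\Lambda^C\eta\le1/(2T)$. Localization and Fatou's lemma yield, in all these cases,
\begin{equation}\label{eq:mom}
\E\,q(\bZ_t)^p\le q(\bZ_0)^p\,e^{t/(2T)},\qquad t\ge0 .
\end{equation}
In particular, if $q(\bY_0)\in[1/\Lambda,\Lambda]$, then
\begin{equation}\label{eq:L8}
\|\bY_t\|_{L^8}\preceq1,\qquad\big\|\,|\bY_t|^{-1}\big\|_{L^8}\preceq1,\qquad\|\bD_t\|_{L^8}\preceq|\bD_0|\qquad(t\le2T).
\end{equation}

\paragraph{Quadratic forms.}
For any matrix $\bM$, let $\bM_r:=e^{r\bB^\top}\bM e^{r\bB}$. It\^o's formula for $s\mapsto\langle\bY_s,\bM_{t-s}\bY_s\rangle$ gives
\begin{equation}\label{eq:quad}
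\begin{split}
\langle\bY_t,\bM\bY_t\rangle={}&\langle\bY_0,\bM_t\bY_0\rangle+\frac2n\int_0^t\tr(\bM_{t-s})\,|\bY_s|^2ds\\
&+\sqrt{\frac2n}\int_0^t\big\langle(\bM_{t-s}+\bM_{t-s}^\top)\,|\bY_s|\bY_s,\,d\bW_s\big\rangle .
\end{split}
\end{equation}
Note that $\|\bM_r\|\preceq e^{-2\alpha r}\|\bM\|$. For $\bM=\bI$, the second term on the right is $(k_{\bB}*|\bY|^2)(t)$.

We will use Lemma~\ref{lem:renewal} in the following form. Suppose that $\varphi=\psi+k*\varphi+\varepsilon$, where all terms are continuous, $\psi$ is deterministic with $|\psi(t)|\le Ke^{-2\alpha t}$, and $\|\varepsilon(t)\|_{L^4}\le K\eta$ on $[0,2T]$. Then
\[
\varphi(t)-U_\infty\int_0^\infty\psi=\psi(t)+\big((U-U_\infty)*\psi\big)(t)-U_\infty\int_t^\infty\psi+(\varepsilon+U*\varepsilon)(t),
\]
and hence
\begin{equation}\label{eq:ren}
\Big\|\varphi(t)-U_\infty\int_0^\infty\psi\Big\|_{L^4}\preceq K(1+t)\big(e^{-2\alpha t}+\eta\big),\qquad t\le2T .
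\end{equation}

\subsection{Contraction}

Given $\bx,\bx'\in\Sph$, start from $\bY_0=\bx/\sqrt{q(\bx)}$ and $\bY_0'=\bx'/\sqrt{q(\bx')}$. In any normed space,
\begin{equation}\label{eq:unit}
\Big\|\frac a{\|a\|}-\frac b{\|b\|}\Big\|\le\frac{2\|a-b\|}{\|a\|}.
\end{equation}
Applying this to the norm $\sqrt q$ shows that $|\bD_0|\preceq|\bx-\bx'|/\sqrt n$.

\paragraph{Step 1: the lengths synchronize.}
Let $\varphi(t):=|\bY_t|^2-|\bY_t'|^2$ and $\psi(t):=|e^{t\bB}\bY_0|^2-|e^{t\bB}\bY_0'|^2$. Then $|\psi(t)|\preceq e^{-2\alpha t}|\bD_0|$. Our normalization gives
\[
\int_0^\infty\psi=q(\bY_0)-q(\bY_0')=0 .
\]
Subtracting two copies of \eqref{eq:quad} with $\bM=\bI$, we obtain $\varphi=\psi+k*\varphi+\varepsilon$. Here $\varepsilon=(k_{\bB}-k)*\varphi+N$, and $N(t)$ is the difference of the two stochastic integrals.

Both $|\varphi|$ and $\big||\bY|\bY-|\bY'|\bY'\big|$ are at most $(|\bY|+|\bY'|)|\bD|$. By \eqref{eq:L8}, this has $L^4$ norm $\preceq|\bD_0|$ on $[0,2T]$. So $\|((k_{\bB}-k)*\varphi)(t)\|_{L^4}\preceq\eta|\bD_0|$. For each fixed $t\le2T$, the Burkholder--Davis--Gundy and Minkowski inequalities give
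\[
\|N(t)\|_{L^4}^2\preceq\frac1n\int_0^te^{-4\alpha(t-s)}|\bD_0|^2ds\preceq\eta^2|\bD_0|^2 .
\]
Thus \eqref{eq:ren} applies with $K\preceq|\bD_0|$. For $t\le T$ we have $\eta\le e^{-2\alpha t}$. Since $r_t:=|\bY_t|-|\bY'_t|$ satisfies $|r_t|\le|\varphi(t)|/|\bY_t|$, H\"older's inequality and \eqref{eq:L8} yield
\[
\|r_t\|_{L^2}\preceq(1+t)e^{-2\alpha t}|\bD_0|,\qquad t\le T .
\]

\paragraph{Step 2: the trajectories synchronize.}
By variation of constants and It\^o's isometry, for $t\le T$,
\begin{align*}
\E|\bD_t|^2&=|e^{t\bB}\bD_0|^2+\int_0^tk_{\bB}(t-s)\,\E r_s^2\,ds\\
&\preceq e^{-2\alpha t}|\bD_0|^2\Big(1+\int_0^t(1+s)^2e^{-2\alpha s}ds\Big)\preceq e^{-2\alpha t}|\bD_0|^2 .
\end{align*}
By \eqref{eq:unit}, $|\bX_t-\bX_t'|\le2\sqrt n|\bD_t|/|\bY_t|$. Cauchy--Schwarz and \eqref{eq:L8} then give $\E|\bX_t-\bX'_t|\preceq e^{-\alpha t}|\bx-\bx'|$. In other words, there is a universal $C_1\ge2$, not depending on $C_0$, such that
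\[
\Lip(P_tf)\le\Lambda^{C_1/2}e^{-\alpha t}\Lip(f),\qquad t\le T .
\]

\paragraph{Step 3: iteration.}
For general $t$, split $[0,t]$ into at most $1+t/T$ intervals of length at most $T$. Since $\Lambda^{C_1t/(2T)}=e^{\kappa\alpha t}$, the semigroup property proves the claimed bound on $\Lip(P_tf)$. Taking $C_0\ge2C_1$ ensures $\kappa\le1/2$.

Finally, $\pi(\mathcal Lh^2)=0$ for smooth $h$, so that $\frac d{dt}\pi\big((P_tf)^2\big)=-2\pi\big(|\nabla_{\Sph}P_tf|^2\big)$. Therefore
\[
\Var_\pi(f)=2\int_0^\infty\pi\big(|\nabla_{\Sph}P_tf|^2\big)dt\preceq\Lip(f)^2 .
\]

\subsection{Total variation}

\paragraph{Upper bound.}
The drift on the sphere is $Z(\bx)=\bB\bx-\frac1n\langle\bx,\bB\bx\rangle\bx$. For a tangent vector $\bv$ at $\bx$,
\[
\langle\nabla_{\bv}Z,\bv\rangle=\langle\bv,\bB\bv\rangle-\tfrac1n\langle\bx,\bB\bx\rangle|\bv|^2\le2\Lambda|\bv|^2 .
\]
Hence $\mathrm{Ric}-\nabla Z\ge-2\Lambda$. The Bakry--\'Emery gradient estimate, which does not require reversibility \cite[Section 2.3]{Wan14}, then states that $|\nabla_{\Sph}P_sh|^2\le e^{4\Lambda s}P_s|\nabla_{\Sph}h|^2$. With $t_0:=1/\Lambda$ and smooth $|f|\le1$, it follows that
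\[
1\ge P_{t_0}f^2-(P_{t_0}f)^2=2\int_0^{t_0}P_s|\nabla_{\Sph}P_{t_0-s}f|^2ds\ge2e^{-4}t_0|\nabla_{\Sph}P_{t_0}f|^2 .
\]
So $\Lip(P_{t_0}f)\preceq1$. The sphere has diameter $2\sqrt n$, and thus part 1 gives $|P_tf(\bx)-\pi(f)|\preceq\sqrt n\,e^{-(1-\kappa)\alpha t}$ for $t\ge t_0$. This is the bound on $d_{\bx}(t)$. For $t<t_0$ it is trivial.

\paragraph{Lower bound.}
Let $R:=|e^{t\bB}\bx|$ and $\bw:=e^{t\bB}\bx/R$. We may assume $R\ge1$. Start from $\bY_0=\bx/\sqrt n$. Since $1/(2T)\le\kappa\alpha$, the bound \eqref{eq:mom} gives $\E|\bY_s|^2\preceq e^{\kappa\alpha t}$ for $s\le t$. The variable $\sqrt n\langle\bw,\bY_t\rangle$ has mean $R$ and variance
\[
2\int_0^t|e^{(t-s)\bB^\top}\bw|^2\,\E|\bY_s|^2ds\preceq e^{\kappa\alpha t}.
\]
By Chebyshev's and Markov's inequalities, outside an event of probability $\preceq e^{\kappa\alpha t}/R$ we have both $\sqrt n\langle\bw,\bY_t\rangle\ge R/2$ and $|\bY_t|\le\sqrt R$. In that case $\langle\bw,\bX_t\rangle\ge\sqrt R/2$.

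Under $\pi$, the function $\langle\bw,\cdot\rangle$ has mean zero and variance $\preceq1$. So the set $\{\langle\bw,\cdot\rangle\ge\sqrt R/2\}$ has $\pi$-measure $\preceq1/R$. This proves the bound on $1-d_{\bx}(t)$.

\subsection{Correlation}

\paragraph{Case 1: $t\ge T$.}
Condition on $\bX_s$ and apply part 1 to $f=\frac1n|\langle\bX_s,\cdot\rangle|$. This function has $\Lip(f)\le n^{-1/2}$ and $\pi(f)\preceq n^{-1/2}$. Hence $\frac1n\E|\langle\bX_s,\bX_{s+t}\rangle|\preceq n^{-1/2}+e^{-\alpha T/2}\preceq\eta^{1/4}$. Also $|\cC_{\bB}(t)|\preceq e^{-\alpha t}\le\sqrt\eta$, which settles this case.

\paragraph{Case 2: $t<T$.}
If $s>T$, we restart the process at time $s-T$ and use $e^{-\alpha T}=\sqrt\eta$. So we may assume $s\le T$. Normalize $q(\bY_0)=1/U_\infty$. Apply \eqref{eq:ren} to $\varphi(r)=|\bY_r|^2$ and $\psi(r)=|e^{r\bB}\bY_0|^2$, bounding $\varepsilon$ as in Step 1. This gives
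\begin{equation}\label{eq:len}
\big\||\bY_r|^2-1\big\|_{L^4}\preceq e^{-\alpha r}+\sqrt\eta,\qquad r\le2T .
\end{equation}
We now make three replacements, each with $L^1$ error $\preceq e^{-\alpha s}+\sqrt\eta$.
\begin{itemize}
\item Replace $\frac1n\langle\bX_s,\bX_{s+t}\rangle$ by $\langle\bY_s,\bY_{s+t}\rangle$. The error is at most $\big|1-|\bY_s||\bY_{s+t}|\big|$, which is bounded by $\big|1-|\bY_s|^2\big|+\big|1-|\bY_{s+t}|^2\big|$.
\item Replace this by $\langle\bY_s,e^{t\bB}\bY_s\rangle$. By It\^o's isometry and \eqref{eq:L8}, the error has $L^2$ norm $\preceq n^{-1/2}$.
\item Replace this by $\cC_{\bB}(t)=\frac2n\int_0^\infty\tr\bM_r\,dr$, where $\bM=e^{t\bB}$. In \eqref{eq:quad} at time $s$, the first term is $\preceq e^{-2\alpha s}$ in size, and the third has $L^2$ norm $\preceq n^{-1/2}$. By \eqref{eq:len}, the second differs from $\cC_{\bB}(t)$ by $\preceq e^{-\alpha s}+\sqrt\eta$ in $L^1$.
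\end{itemize}
This completes the proof of Theorem~\ref{thm:det}.

\section{Proof for random couplings (Theorems~\ref{thm:cutoff}--\ref{thm:univ})}\label{app:main}

Throughout this section we take
\[
\mu:=\beta\nu,\qquad\bB:=\bA-\mu\bI,\qquad k(t):=2e^{-2\mu t}g(\beta t).
\]
By \eqref{eq:planch}, $\int k=\chi(\nu)/\beta=1$. By \eqref{eq:g} and $\gamma\le1$, we have $2\gamma k\le-k'\le(2+8\beta)k$. Integrating from $t$ to $\infty$ gives
\begin{equation}\label{eq:hazard}
2\gamma\bar k\le k\le(2+8\beta)\bar k .
\end{equation}
So the hazard rate condition holds whenever $\alpha\le\gamma$ and $\Lambda\ge2+8\beta$.

\subsection{Proof of Theorems~\ref{thm:cutoff} and~\ref{thm:steady}}

Choose $\rho:=\gamma/(4(1+\beta)\log n)$ and $\alpha:=\gamma-2\beta\rho$. Then $\gamma-\alpha\le\gamma/(2\log n)$. Proposition~\ref{prop:rate} gives $\min\{\rho,\alpha\}\ge L^{-C}\ge n^{-1/100}$ if $c_0$ is small. Work on the event of Lemma~\ref{lem:rmt} with $\bv=\bx_0/\sqrt n$.

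We have $\|\bB\|\le5\beta+1$, and $\|e^{t\bB}\|\le16\rho^{-2}e^{-\alpha t}$ by \eqref{eq:expJ}. Applying part 2 of Lemma~\ref{lem:rmt} to exponentials, and using \eqref{eq:planch}, we get
\begin{equation}\label{eq:compare}
\max\Big\{|k_{\bB}(t)-k(t)|,\ \big|\tfrac2n|e^{t\bB}\bx_0|^2-k(t)\big|\Big\}\le2n^{-1/25}e^{-2\alpha t},\qquad
|\cC_{\bB}(t)-\cC(t)|\le\frac{n^{-1/25}}\alpha .
\end{equation}
Hence, for small $c_0$, Assumption~\ref{as:B} holds with $\Lambda=L^C$ and $\eta=n^{-1/30}$. Theorem~\ref{thm:steady} now follows from parts 1 and 3 of Theorem~\ref{thm:det}.

Next let $t\le2t_\star=(\log n)/\gamma$. Then $e^{\kappa\alpha t}\le\Lambda^{30C_1}$ and $e^{2(\gamma-\alpha)t}\le e$. By \eqref{eq:g} and \eqref{eq:compare},
\[
\tfrac1n|e^{t\bB}\bx_0|^2\ge\big(c(1+\beta t)^{-3}-e\,n^{-1/25}\big)e^{-2\gamma t}\ge L^{-C}e^{-2\gamma t}.
\]
Since $\sqrt n=e^{\gamma t_\star}$, part 2 of Theorem~\ref{thm:det} gives both inequalities in \eqref{eq:cutoff}.

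\subsection{Proof of Theorem~\ref{thm:spike}}

Fix a small constant $\rho>0$ with $2\beta\rho\le\gamma/50$, and with $1+\rho<\theta$ if $\theta>1$. In this subsection, implied constants may depend on $\beta,\tau,\theta,\rho$. Work on the event of Lemma~\ref{lem:rmt} with parameter $\rho/2$ and $\bv=\bu$. Write $\bJ_\theta:=\bJ+\theta\bu\bu^\top$.

\paragraph{Step 1: isolating the outlier.}
The eigenvalues of $\bJ_\theta$ in $\cD_\rho$ are the zeros of
\[
F(z):=\frac{\det(z-\bJ_\theta)}{\det(z-\bJ)}=1-\theta\bu^\top(z-\bJ)^{-1}\bu=1-\frac\theta{\zeta(z)}+O(n^{-1/25}).
\]
The last estimate is uniform on $\cD_\rho$. It follows from \eqref{eq:neumann} and part 2 of Lemma~\ref{lem:rmt}, with $f_1=1$ and $f_2=(z-\cdot)^{-1}$.

The function $1-\theta/\zeta$ is bounded away from zero on $\Gamma_\rho$, so we may apply Rouch\'e's theorem in the variable $1/\zeta$. If $\theta\le1$, then $F$ has no zero in $\cD_\rho$, and we set $\bPi:=\bm0$. If $\theta>1$, then $F$ has exactly one zero $\lambda_n$ there, and $\lambda_n=\lambda+o(1)$. It is real, because its conjugate is also a zero. We then let $\bPi=\bv\bw^\top$ be its spectral projector, with $\bv,\bw$ real and $|\bw|=1$, and we put $\sigma_n:=\beta\lambda_n-\mu$.

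On $\Gamma_\rho$, the difference
\[
(z-\bJ_\theta)^{-1}-(z-\bJ)^{-1}=\frac{\theta}{F(z)}(z-\bJ)^{-1}\bu\bu^\top(z-\bJ)^{-1}
\]
has Frobenius norm $O(1)$. Integrating against $e^{tz}$ over $\Gamma_\rho$ yields
\begin{equation}\label{eq:rankone}
\big\|e^{t\bJ_\theta}(\bI-\bPi)-e^{t\bJ}\big\|_{\mathrm F}=O\big(e^{(1+\tau+2\rho)t}\big).
\end{equation}
The case $t=0$ shows that $\|\bPi\|_{\mathrm F}=O(1)$.

For $\sigma\in\R$, define $\bB_\sigma:=\bB(\bI-\bPi)+\sigma\bPi$, so that $e^{t\bB_\sigma}=e^{t\bB}(\bI-\bPi)+e^{\sigma t}\bPi$. Suppose that $\alpha\in(0,\gamma-2\beta\rho]$ is a constant and $-2\le\sigma\le-\alpha$. By \eqref{eq:rankone},
\[
\|e^{t\bB_\sigma}-e^{t(\beta\bJ-\mu\bI)}\|_{\mathrm F}=O(e^{-\alpha t}).
\]
Together with Lemma~\ref{lem:rmt} and \eqref{eq:expJ}, this gives
\begin{equation}\label{eq:Bsigma}
\|e^{t\bB_\sigma}\|=O(e^{-\alpha t}),\qquad|k_{\bB_\sigma}(t)-k(t)|=O(n^{-1/25}e^{-2\alpha t}).
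\end{equation}
Thus $\bB_\sigma$ satisfies Assumption~\ref{as:B} with $\Lambda=O(1)$ and $\eta=n^{-1/30}$, and so $\kappa=o(1)$.

\paragraph{Step 2: the case $\theta<\theta_{\mathrm c}$.}
Let $\gamma_\theta:=\beta(\nu-\lambda)\in(0,\gamma]$. Decrease $\rho$ so that $\alpha:=\gamma_\theta-2\beta\rho$ is positive. If $\theta>1$, then $\bB=\bB_{\sigma_n}$ and $\sigma_n\to-\gamma_\theta$. If $\theta\le1$, then $\bB=\bB_{-1}$. In both cases Theorem~\ref{thm:det} applies to $\bB$ and gives $\tmix(\delta)\le(1+o(1))(\log n)/(2\alpha)$. As $\rho$ is arbitrarily small, this is the required upper bound.

For the lower bound, let $t\le(\log n)/(2\gamma_\theta)$. We claim that $\|e^{t\bB}\|\ge n^{-o(1)}e^{-\gamma_\theta t}$. If $\theta>1$, this follows from $\|e^{t\bB}\|\ge e^{\sigma_nt}$. If $\theta\le1$, it follows from $2\|e^{t\bB}\|^2\ge k_{\bB}(t)$, \eqref{eq:g} and \eqref{eq:Bsigma}, because $e^{2(\gamma-\alpha)t}\le n^{1/50}$. Choosing $\bx\in\Sph$ with $|e^{t\bB}\bx|=\sqrt n\|e^{t\bB}\|$, we obtain
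\[
1-d_{\bx}(t)\le n^{-1/2+o(1)}e^{\gamma_\theta t}.
\]
This proves part 1.

\paragraph{Step 3: the case $\theta>\theta_{\mathrm c}$.}
Now $\sigma_n\to\sigma_\infty:=\beta(\lambda-\nu)>0$. We show that the hyperplane $\{\bw^\top\by=0\}$ repels the process.

Let $q$ and $\bQ$ be built from the stable matrix $\bB_{-1}$, so that \eqref{eq:Q} holds for $\bB_{-1}$. Let $\cG$ be the generator of the lift \eqref{eq:lift} for the true matrix $\bB=\bB_{-1}+(1+\sigma_n)\bv\bw^\top$. Define
\[
m(\by):=\bw^\top\by/\sqrt{q(\by)} .
\]
This function is bounded, odd and homogeneous of degree zero. We have $\cG(\bw^\top\by)=\sigma_n\bw^\top\by$ and
\[
\cG q=\big(\tfrac2n\tr\bQ-1\big)|\by|^2+2(1+\sigma_n)(\bw^\top\by)(\bv^\top\bQ\by)=O(\eta+|m|)\,q .
\]
In the chain rule for $\cG m$, every term with a product of two gradients carries a factor $1/n$. Therefore
\[
\cG m=\big(\sigma_n+O(\eta+|m|)\big)m+O(1/n),\qquad\tfrac1n|\by|^2|\nabla m|^2=O(1/n).
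\]
Choose a small constant $m_0>0$ such that $m(\bw)\ge2m_0$, and such that $\cG m\ge\sigma_\infty m_0/2$ on $\{m_0\le m\le2m_0\}$. For a constant $a>0$, the function $H:=e^{-an(m-m_0)}$ satisfies
\[
\cG H=an\big(-\cG m+O(a)\big)H .
\]
If $a$ is small, this is non-positive on $\{m_0\le m\le2m_0\}$. It is $O(ne^{-am_0n})$ on $\{m\ge2m_0\}$.

Start the process at $\bx=\sqrt n\,\bw$. By optional stopping, it reaches $\{m=m_0\}$ before time $t$ with probability $O((1+nt)e^{-am_0n})$. On the other hand, $\pi(m>0)\le1/2$ by symmetry. So $d_{\bx}(t)\ge1/2-o(1)$ for $t\le e^{am_0n/2}$, which proves part 2.

\subsection{Proof of Theorem~\ref{thm:univ}}

Realize the matrices for all $n$ as rescaled corners of one infinite array. We use two known results, each of which holds almost surely.
\begin{itemize}
\item For every noncommutative polynomial $p$, we have $\|p(\bJ,\bJ^\top)\|\to\|p(\sfc,\sfc^*)\|$ and $\frac1n\tr p(\bJ,\bJ^\top)\to\langle\Omega,p(\sfc,\sfc^*)\Omega\rangle$. This is \cite[Theorem 1 and Corollary 1]{And13}, applied to the independent Wigner matrices $\bS$ and $-i\bK$.
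\item The empirical spectral distribution of $\bJ$ converges to the uniform law on the ellipse with semi-axes $1+\tau$ and $1-\tau$ \cite{NO15}.
\end{itemize}
Fix a small $\rho>0$ and let $\alpha:=\gamma-2\beta\rho$. Apply the first result to $100-(z-\bJ)^*(z-\bJ)$, with $z$ in a finite net of $\{|z|\le4\}$. It shows that the least singular value of $z-\bJ$ converges to that of $z-\sfc$, uniformly in $|z|\le4$. By \eqref{eq:neumann}, part 1 of Lemma~\ref{lem:rmt} holds for large $n$, and hence so does \eqref{eq:expJ}.

The first result also gives $k_{\bB}(t)\to k(t)$ for each $t$. By dominated convergence, $\int|k_{\bB}-k|\to0$. So Assumption~\ref{as:B} holds with $\Lambda$ fixed and $\eta\to0$, which makes $\kappa=o(1)$.

The second result supplies an eigenvalue of $\bJ$ with real part at least $1+\tau-o(1)$. Thus $\|e^{t\bB}\|\ge e^{-(\gamma+o(1))t}$. Part 2 of Theorem~\ref{thm:det} now yields
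\[
(1-o(1))\frac{\log n}{2\gamma}\le\tmix(\delta)\le(1+o(1))\frac{\log n}{2\alpha},
\]
and it remains to let $\rho\to0$.

\section{Proof of the auxiliary results}\label{app:aux}

\subsection{Proof of Lemma~\ref{lem:free}}

The $e_m$ are unit tensors of different degrees, so they are orthonormal. From $V_-^*V_+=\tau$ we get the factorization
\[
z-\sfc=\zeta^{-1}(\zeta-V_-^*)(\zeta-V_+).
\]
Expanding the inverse of each factor in a Neumann series, and using $V_-^*\Omega=0$, gives \eqref{eq:neumann}.

Next, $\sfc e_m=e_{m+1}+\tau e_{m-1}$, where $e_{-1}:=0$. Hence $e^{t\sfc}\Omega=\sum_m\xi_m(t)e_m$ with real coefficients, and $g'=2(1+\tau)\sum_m\xi_m\xi_{m+1}$. Cauchy--Schwarz gives the first bound in \eqref{eq:g}.

For the second bound, define a linear functional on finite combinations of the $e_m$ by $\Psi(e_m):=1+\tau+\cdots+\tau^m$. Direct calculation shows $\Psi(\sfc e_m)=(1+\tau)\Psi(e_m)$. Let $p$ be the Taylor polynomial of the exponential of degree $M$. Since $p(t\sfc)\Omega$ lies in the span of $e_0,\ldots,e_M$,
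\[
p((1+\tau)t)=\Psi\big(p(t\sfc)\Omega\big)\le(M+1)^{3/2}\|p(t\sfc)\Omega\| .
\]
Both Taylor remainders are at most $\sum_{j>M}(2t)^j/j!\le e^{2et-M}$. Taking $M=\lceil C(1+t)\rceil$ gives $(M+1)^{3/2}\sqrt{g(t)}\ge\frac12e^{(1+\tau)t}$, as required.

Finally, the function $r\mapsto e^{-xr}e^{r\sfc}\Omega\,\mathbf 1_{r\ge0}$ has Fourier transform $(x+i\omega-\sfc)^{-1}\Omega$. By \eqref{eq:neumann}, its squared norm is $(|\zeta(x+i\omega)|^2-1)^{-1}$, which is even in $\omega$. Plancherel's identity gives \eqref{eq:planch}.

\subsection{Proof of Lemma~\ref{lem:rmt}}

We use \cite[Theorems 2.1 and 2.8]{BBvH23}. Let $\bG=\bG_0+\sum_i\xi_i\bG_i$, where the $\bG_i$ are Hermitian $d\times d$ matrices and the $\xi_i$ are independent standard Gaussians. Let $\bG_\free=\bG_0\otimes1+\sum_i\bG_i\otimes s_i$, where the $s_i$ are free semicircular with trace $\phi$. Put $\sigma^2:=\|\sum_{i\ge1}\bG_i^2\|$, and let $v^2$ be the norm of the covariance matrix of the entries of $\bG$. Then:
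\begin{itemize}
\item with probability at least $1-e^{-x^2}$, the spectrum of $\bG$ lies within $C\big(\sqrt{v\sigma}\log^{3/4}d+vx\big)$ of that of $\bG_\free$;
\item for $h>0$, $\big\|\E(\bG-ih)^{-1}-(\mathrm{id}\otimes\phi)(\bG_\free-ih)^{-1}\big\|\lesssim v^2\sigma^2h^{-5}$.
\end{itemize}
We apply these to Hermitian dilations $\bG=\left(\begin{smallmatrix}\bm0&\bM\\\bM^*&\bm0\end{smallmatrix}\right)$. In each case below, $d\le4n$, $\sigma\lesssim1$ and $v\lesssim n^{-1/2}$.

We first identify the free model of $\bJ$. The matrices $\bS$ and $-i\bK$ are independent, and each has second moment $\bI$. In the free Wick formula, remove one adjacent pair at a time. This shows that
\[
(\mathrm{id}\otimes\phi)\,p(\bJ_\free,\bJ_\free^*)=\langle\Omega,p(\sfc,\sfc^*)\Omega\rangle\,\bI
\]
for every polynomial $p$. The traces involved are faithful. So $\sfc\mapsto\bJ_\free$ extends to an isomorphism of the generated $C^*$-algebras, and the identity extends to resolvents.

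\paragraph{Part 1.}
Take $x=\log n$. The choice $\bM=\bJ$ gives $\|\bJ\|\le\|\sfc\|+o(1)\le3$, which also handles $|z|\ge4$. For $z\in\cD_\rho$, the least singular value of $z-\sfc$ is at least $\rho^2/2$, by \eqref{eq:neumann}. Take $\bM=z-\bJ$, and a union bound over a $1/n$-net of $\cD_\rho\cap\{|z|\le4\}$. On this set, the least singular value of $z-\bJ$ is then at least $\rho^2/2-Cn^{-1/4}\log n\ge\rho^2/4$. Call this event $\mathcal E$. Its probability is $1-O(1/n)$.

\paragraph{Part 2.}
For $z,w\in\Gamma_\rho$, take
\[
\bM=\begin{pmatrix}z-\bJ^\top&-\bI\\\bm0&w-\bJ\end{pmatrix}.
\]
The upper right block of $\bM^{-1}$ is $(z-\bJ^\top)^{-1}(w-\bJ)^{-1}$, so this product is a block of $\bG^{-1}$. On $\mathcal E$ we have $\|\bG^{-1}\|\lesssim\rho^{-4}$, and the same bound holds for $\bG_\free^{-1}$. Shifting either operator by $ih$ changes its inverse by $O(h\rho^{-8})$.

By the Gaussian Poincar\'e inequality, a bilinear form of $(\bG-ih)^{-1}$ in unit vectors has standard deviation $\lesssim vh^{-2}$. With $h=n^{-1/6}$ we conclude that
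\[
\E\Big[\mathbf 1_{\mathcal E}\Big|\bv^\top(z-\bJ^\top)^{-1}(w-\bJ)^{-1}\bv-\big\langle\Omega,(z-\sfc^*)^{-1}(w-\sfc)^{-1}\Omega\big\rangle\Big|\Big]
\lesssim\frac h{\rho^8}+\frac1{nh^5}+\frac1{\sqrt n\,h^2}\lesssim n^{-1/12}.
\]
Averaging over the standard basis vectors gives the same bound for the normalized trace. By Markov's inequality, with probability $1-O(n^{-1/25})$ the integrals of both errors over $\Gamma_\rho\times\Gamma_\rho$ are at most $n^{-1/25}$. Cauchy's formula in $z$ and $w$ then proves part 2 for all $f_1,f_2$ at once.

\subsection{Proof of Lemma~\ref{lem:renewal}}

Since $1=\bar k+k*1$, we have $\bar k+U*\bar k=1$. Thus $0\le U=k+U*k\le\Lambda$. Integrating the hazard rate condition gives $2\alpha\le U_\infty\le\Lambda$.

Let $j:=k-2\alpha\bar k\ge0$. Then $U=2\alpha+j+j*U$ and $U_\infty=2\alpha+U_\infty\int_0^\infty j$. So $w:=U-U_\infty$ satisfies
\[
w(t)=(j*w)(t)+j(t)-U_\infty\int_t^\infty j .
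\]
Let a tilde denote multiplication by $e^{2\alpha t}$, and put $S(t):=e^{2\alpha t}\bar k(t)$. Differentiation shows $S=1-\tilde j*1$, and in particular $\int_t^\infty\tilde j\le S(t)$. Hence both $\tilde j(t)$ and $U_\infty e^{2\alpha t}\int_t^\infty j$ lie in $[0,\Lambda S(t)]$. It follows that $|\tilde w|\le\tilde j*|\tilde w|+\Lambda S$, that is,
\[
|\tilde w|-\Lambda\le\tilde j*(|\tilde w|-\Lambda).
\]
Gronwall's inequality, applied to the positive part, gives $|\tilde w|\le\Lambda$.

\subsection{Proof of Proposition~\ref{prop:rate}}\label{app:rate}

Write $\epsilon:=1-\tau$ and $x=1+\tau+h$. The curve $|\zeta|=e^r$ is the ellipse with semi-axes
\[
a(r):=(1+\tau)\cosh r+\epsilon\sinh r\qquad\text{and}\qquad a'(r)=\epsilon\cosh r+(1+\tau)\sinh r .
\]
Insert $(e^{2s}-1)^{-1}=\int_s^\infty dr/(2\sinh^2r)$ into \eqref{eq:chi} and exchange the integrals. This gives
\begin{equation}\label{eq:layer}
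\chi(x)=\frac1\pi\int_0^\infty\frac{a'(r)\sqrt{(1-x^2/a(r)^2)_+}}{\sinh^2r}\,dr .
\end{equation}

\paragraph{Existence and bounds.}
By \eqref{eq:g} and \eqref{eq:planch}, $\chi$ is continuous and strictly decreasing, with $1/(h+4)\le\chi(x)\le1/h$. Suppose that $4h\le\epsilon$. For $r\in[2h/\epsilon,4h/\epsilon]$ we have $a'\ge\epsilon$, $a-x\ge h$ and $a\le4$. So \eqref{eq:layer} gives
\[
\chi(x)\ge c\,\epsilon^2/\sqrt h .
\]
Thus $\chi$ takes every positive value, and $\nu$ exists and is unique.

At $x=\nu$ we have $\gamma=\beta h$. The preceding bounds become $1-4\beta\le\gamma\le1$ and $\gamma\ge\min\{\beta\epsilon/4,\,c\epsilon^4/\beta\}$. Using the first for $\beta\le1/8$ and the second otherwise proves $\gamma\ge c\epsilon^4/(1+\beta)$.

\paragraph{Weak asymmetry.}
Let $h=\ell\epsilon^4$ with $\ell>0$ fixed, and let $\epsilon\to0$. Fix a large $M$ and split \eqref{eq:layer} into three ranges.
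\begin{itemize}
\item For $r=\epsilon^3s$ with $s\le M$, we have $a'\sim\epsilon$ and $1-x^2/a^2=\epsilon^4(s-\ell+o(1))$. The contribution tends to $\frac1\pi\int_\ell^Ms^{-2}\sqrt{s-\ell}\,ds$, which tends to $1/(2\sqrt\ell)$ as $M\to\infty$.
\item For $M\epsilon^3\le r\le1/M$, we have $a'\lesssim\epsilon+r$ and $a-x\lesssim r(\epsilon+r)$. The integrand is $\lesssim1+(\epsilon/r)^{3/2}$, so the contribution is $O(M^{-1/2})$.
\item For $r\ge1/M$, dominated convergence gives the limit $\frac2\pi\int_{1/M}^\infty dr/\cosh r$, which tends to $1$ as $M\to\infty$.
\end{itemize}
Therefore $\chi(1+\tau+\ell\epsilon^4)\to1+1/(2\sqrt\ell)$. By monotonicity, $\nu-1-\tau\sim\epsilon^4/(4(\beta-1)^2)$. This is the first claim in \eqref{eq:scales}.

For the second, $r_0:=\log\zeta(\nu)$ solves $a(r_0)=\nu$, so that $r_0\sim\epsilon^3/(4(\beta-1)^2)$. The function $\cC$ is integrable by \eqref{eq:g} and \eqref{eq:planch}. Fourier inversion in \eqref{eq:rate} gives
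\[
\int_0^\infty\cC(t)\,dt=\frac1{\beta^2(e^{2r_0}-1)}\sim\frac{2(\beta-1)^2}{\beta^2\epsilon^3},
\]
which concludes the proof.

\end{document}
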